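\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{H\"older continuity and optimal exponents for a very degenerate elliptic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} The congested transport equation $\nabla\cdot((|\nabla u|-1)_+^{q-1}\nabla u/|\nabla u|)=f$ is studied for $q>1$ and $f\in L^r$, $r>d$. The field $(|\nabla u|-1)_+\nabla u/|\nabla u|$, which was known to be continuous, is shown to be H\"older continuous in every dimension $d$. In dimension two the optimal exponent is found for all $q$ and $r$. It equals $2/3$ when $f=0$.

\section{Introduction}

The subject of this paper is the scalar equation
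\begin{equation}\label{eq}
\nabla\cdot(F(\nabla u))=f,\qquad F=\nabla H,\qquad H(z)=\frac1q(|z|-1)_+^q,\quad q>1,
\end{equation}
in an open subset of $\R^d$. It was brought into the theory of traffic congestion by Brasco, Carlier and Santambrogio \cite{BCS}, where $F(\nabla u)$ is the optimal flow. The equation carries no information on the values of $\nabla u$ inside the unit ball, so the natural unknown is $G(\nabla u)$, where
$$G(z)=(|z|-1)_+\frac{z}{|z|},\qquad F=|G|^{q-2}G.$$

Santambrogio and Vespri \cite{SV} proved that $G(\nabla u)$ is continuous when $d=2$, $f\in L^{2+\ve}$ and $F(\nabla u)\in H^1\cap L^\infty$. Colombo and Figalli \cite{CF} obtained continuity in every dimension. B\"ogelein, Duzaar, Giova and Passarelli di Napoli \cite{BDGP} treated systems, and more general integrands were considered in \cite{Gri,Str}. These proofs estimate truncations such as $(|\nabla u|-1-\delta)_+$, and the estimates deteriorate as $\delta\to0$. Strunk \cite[Remark 3.8]{Str} records two questions as open even for the model equation: whether $G(\nabla u)$ is H\"older continuous, and what its best modulus of continuity is.

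We answer the first question for \eqref{eq} in every dimension: if $f\in L^r$ with $r>d$, then $G(\nabla u)$ is locally H\"older continuous (Theorem \ref{holder}). In the plane, which is the setting of \cite{SV}, we also find the best exponent. If $f=0$, then $G(\nabla u)\in C^{0,2/3}_{loc}$, and $2/3$ is optimal for every $q$ (Theorem \ref{twothirds}). If $f\in L^r$, $2<r\le\infty$, the supremum of the exponents valid for all solutions is
\begin{equation}\label{astar}
\alpha^*=\min\Big\{\frac23,\ 1-\frac2r,\ \alpha_r\Big\},\qquad \alpha_r=\frac{2(r-2)}{(2q-1)r-1},\quad \alpha_\infty=\frac2{2q-1},
\end{equation}
and it is attained whenever $\alpha^*<2/3$ (Theorem \ref{optimal}). In particular, for $q\ge2$ and $r<\infty$ the optimal space is exactly $C^{0,\alpha_r}_{loc}$.

The papers \cite{SV,CF} allow any convex $H$ which is elliptic outside the unit ball. No H\"older estimate holds in that generality. Indeed, let $H(z)=h(|z|)$ with $h'(1+\tau)=e^{-1/\tau}$ for small $\tau>0$. The function $u(x_1)$ with $u'=1$ for $x_1\le0$ and $u'=1+1/|\ln x_1|$ for small $x_1>0$ is then a solution with bounded $f$. This is why we work with the integrand in \eqref{eq}.

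The H\"older estimate starts from the scheme of \cite{CF}, which combines the weak Harnack inequality for $\partial_eu$ with a theorem of Savin \cite{Sav}. What we add is that each direction $e$ is treated on its own thin tube, whose shape depends on the solution as in DiBenedetto's intrinsic scaling \cite{DiB}. As the tubes become thinner, \eqref{eq} turns into a first order mean field game system. For that system, in one space variable and under assumptions on the data, Cardaliaguet, Mu\~noz and Porretta \cite{CMP} proved H\"older continuity of the density by intrinsic scaling.

For the optimal exponents we compare $u$ with a special solution that has the same derivatives up to order two at a point, and we count nodal domains. This idea comes from the curvature estimate of Finn and Osserman \cite{FO} for minimal graphs. The special solutions are given by the classical hodograph transform, which also underlies the sharp regularity of planar $p$-harmonic functions \cite{IM}. Where their flux vanishes they are filled in with Aronsson's function \cite{Aro}. See \cite{Bru,Xu} for recent work on the related exponent $1/3$ for planar $\infty$-harmonic functions.

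All our results are interior and scalar. We do not determine the optimal exponent for $d\ge3$. When $\alpha^*=2/3$ and $f\neq0$, we do not decide whether the endpoint is attained. The plan of the paper is given at the end of Section 2.

\section{The equation, the rescalings and the strategy}

Let $\Omega\subset\R^d$ be open, $d\ge2$, and let $f\in L^r_{loc}(\Omega)$ with $d<r\le\infty$. A solution is a function $u\in W^{1,q}_{loc}(\Omega)$ satisfying \eqref{eq} in the sense of distributions. We set
$$\beta=q-1,\qquad s=(|\nabla u|-1)_+,\qquad \nu=\nabla u/|\nabla u|\ \text{ where }s>0,$$
and $K$ always denotes a number $\ge1$. Inequalities on the gradient of a Lipschitz function hold almost everywhere. When they are linear in the gradient, mollification allows us to integrate them along every curve.

We rely on two known results. The first is taken from \cite{BDGP}; for the gradient bound see also \cite{FFM}.

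\begin{lemma}\label{known}
Every solution is locally Lipschitz and $G(\nabla u)$ is continuous. If $f=0$ in a ball $B_R\Subset\Omega$, then $\sup_{B_{R/2}}|\nabla u|^q\le C(d,q)\big(1+R^{-d}\int_{B_R}|\nabla u|^q\big)$.
\end{lemma}

Hence $(\partial_eu-1)_+$ is continuous for every unit vector $e$. The set $\{s>0\}$ is open and $u$ is $C^1$ there; if $f=0$, it is analytic there. The second result is a special case of \cite[Theorem 1.1]{Sav}.

\begin{lemma}\label{savin}
Let $A$ be a smooth field of nonnegative symmetric matrices on $\R^d$, with $A\ge\Lambda^{-1}I$ on $B_{1/4}$ and $\|A\|_{C^2(B_{1/4})}\le\Lambda$. There is $\ve_0(d,\Lambda)>0$ such that every viscosity solution of $\tr(A(\nabla v)D^2v)=0$ in $B_{1/2}$ with $|v|\le\ve_0$ is $C^2$ in $B_{1/4}$, with $|\nabla v|\le1/4$ and $|D^2v|\le1$ there.
\end{lemma}

\paragraph{Rescalings.} Let $Q_\rho=\{(t,y)\in\R\times\R^{d-1}:|t|<\rho,\ |y|<\rho\}$. Given $x_0$, a unit vector $e$ and $L,M>0$, identify $e^\perp$ with $\R^{d-1}$ and define the tube
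$$T_e(x_0;L,M)=\{x_0+L(te+\sqrt M\,y):(t,y)\in Q_1\}.$$
The \emph{rescaling} of $u$ in this tube is the function $w$ given by
$$u\big(x_0+L(te+\sqrt M\,y)\big)=u(x_0)+Lt+ML\,w(t,y).$$
For $\xi=(\xi_0,\xi')$ set $Z_M(\xi)=(1+M\xi_0)e+\sqrt M\,\xi'$, so that $\nabla u=Z_M(\nabla w)$, and
$$P_M(\xi)=\frac{|Z_M(\xi)|-1}{M}=\frac{2\xi_0+|\xi'|^2+M\xi_0^2}{1+|Z_M(\xi)|},\qquad H_M=\frac1q(P_M)_+^q .$$
Note that $P_M(\xi)\ge\xi_0$. The last expression for $P_M$ extends to $M=0$, with $P_0(\xi)=\xi_0+|\xi'|^2/2$, and $\nabla H_M\to\nabla H_0$ locally uniformly as $M\to0$. The function $w$ solves
\begin{equation}\label{resc}
\nabla\cdot(\nabla H_M(\nabla w))=\tilde f,\qquad \tilde f(t,y)=LM^{-\beta}f\big(x_0+L(te+\sqrt M\,y)\big).
\end{equation}
For $a\in e^\perp$ let $e_a=(e+\sqrt M\,a)/\sqrt{1+M|a|^2}$. Since $\sqrt{1+\tau}\le1+\tau/2$, for $k>0$ we have
\begin{equation}\label{ea}
\partial_{e_a}u\le1+kM\quad\Longrightarrow\quad w_t+a\cdot\nabla_yw\le k+\tfrac12(1+kM)|a|^2 .
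\end{equation}

\begin{lemma}\label{ell}
On $\{|\xi|\le\Lambda,\ P_M(\xi)\ge1/\Lambda\}$ the function $H_M$ is analytic, and its derivatives and the inverse of its Hessian are bounded uniformly in $M\in[0,K]$. Suppose that $w$ solves \eqref{resc} with $\tilde f\in L^r$, and that $\nabla w$ takes values in a convex subset of this set. Then $\nabla w$ satisfies interior $C^{0,\gamma}$ estimates, uniformly in $M$, for every $\gamma\in(0,1)$ with $\gamma\le1-d/r$. If $\tilde f=0$, then $w$ is analytic.
\end{lemma}

\begin{proof}
The function $P_M(\xi)$ is analytic in $(M,\xi)$ where it is positive. There $D^2H_M$ is positive definite: for $M>0$ because $D^2H$ is, and for $M=0$ because
$$D^2H_0=\beta P_0^{\beta-1}(1,\xi')\otimes(1,\xi')+P_0^\beta\,\mathrm{diag}(0,I).$$
Compactness gives the uniform bounds. The rest is the standard theory of uniformly elliptic equations: De Giorgi's theorem followed by $W^{2,r}$ estimates \cite{GT}, and Hopf's analyticity theorem.
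\end{proof}

\begin{lemma}\label{tubes}
Let $0<M\le M'\le K$ and $C_K=3+\sqrt K$. If $\sin\angle(e,e')\le\sqrt{2M'}$, then
$$B(x_0,L\sqrt{M/K})\subset T_e(x_0;L,M)\subset T_{e'}(x_0;C_KL,M').$$
\end{lemma}

\begin{proof}
The first inclusion is clear. A vector $L(te+\sqrt M\,y)$ with $(t,y)\in Q_1$ has length less than $L\sqrt{1+K}$. Its component orthogonal to $e'$ has length less than $L(\sqrt{2M'}+\sqrt M)\le3L\sqrt{M'}$.
\end{proof}

\paragraph{Strategy.} Suppose that $s$ is of order $M$ and that $\nabla u$ makes an angle of order $\sqrt M$ with $e$. Then the equation is uniformly elliptic in the variables of $T_e(x_0;L,M)$. Passing from a tube to the ball it contains costs a factor $\sqrt M$, and paying this factor at each step of an iteration would destroy any H\"older estimate. In Section 3 we therefore keep all the tubes centred at $x_0$ throughout the iteration, and pass to balls only at the end. This settles the case $f=0$. Section 4 reaches $f\in L^r$ by comparison. Section 5 proves the exponent $2/3$ in the plane by counting nodal domains. Section 6 combines this count with a blow-up to obtain \eqref{astar}, and Section 7 gives applications.

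\section{H\"older continuity for $f=0$ in any dimension}

\begin{lemma}\label{alt}
Let $f=0$ and $0<M\le K$. Suppose that, for every unit vector $e$, we have $T_e(x_0;L,M)\subset\Omega$ and $\partial_eu\le1+M$ in $T_e(x_0;L,M)$. There are $\eta,\rho\in(0,1/2)$ and $C$, depending only on $d,q,K$, such that one of the following holds:
\begin{itemize}
\item[(i)] for every $e$ we have $\partial_eu\le1+(1-\eta)M$ in $T_e(x_0;\rho L,M)$;
\item[(ii)] $|G(\nabla u(x))-G(\nabla u(x_0))|\le CM\,\dfrac{|x-x_0|}{L\sqrt M}$ for $|x-x_0|<\rho L\sqrt M$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $e$ and let $w$ be the rescaling in $T_e(x_0;L/C_K,M)$. By Lemma \ref{tubes} this tube lies in $T_{e_a}(x_0;L,M)$ whenever $|a|\le1$. Hence \eqref{ea} gives
\begin{equation}\label{cone}
w_t+a\cdot\nabla_yw\le1+K|a|^2\quad\text{in }Q_1,\text{ for all }|a|\le1.
\end{equation}
In particular $w_t\le1$. On the open set $O=\{w_t>1/4\}$ we also have $|\nabla_yw|\le1+K$ and $P_M(\nabla w)>1/4$. There $w$ is smooth and $w_t$ solves $\nabla\cdot(D^2H_M(\nabla w)\nabla w_t)=0$. By Lemma \ref{ell}, the ellipticity constants of this equation depend only on $d,q,K$.

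Extend the coefficients by the identity outside $O$, and set $g=\min\{1-w_t,1/2\}$. Since $(w_t)_+$ is continuous, $g$ is constant near each point outside $O$. Thus $g$ is a nonnegative, locally Lipschitz supersolution in all of $Q_1$.

If $\inf_{Q_{1/2}}g\ge\eta$ for every $e$, then (i) holds for any $\rho\le1/(2C_K)$. Suppose instead that $\inf_{Q_{1/2}}g<\eta$ for some $e$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\int_{Q_{3/4}}g\le C\eta$. Testing with $\chi^2/(g+\eta)$, where $\chi$ is a cutoff function, gives $\int_{Q_{3/4}}|\nabla g|^2(g+\eta)^{-2}\le C$. By the Cauchy--Schwarz inequality, $\int_{Q_{3/4}}|\nabla g|\le C\sqrt\eta$. Therefore
\begin{equation}\label{lines}
\int_{|y|<3/4}\ \max_{|t|\le3/4}g(t,y)\,dy\le C\sqrt\eta .
\end{equation}

We show that $v=w-t$ is small. Fix $\delta\in(0,1/8)$. If $\eta$ is small enough, \eqref{lines} shows that every $y$ with $|y|<1/2$ is within distance $\delta$ of some $y''$ with $\max_{|t|\le3/4}g(t,y'')\le\delta^2$. For such a point,
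$$v(-\tfrac34,y'')\le v(\tfrac34,y'')+2\delta^2.$$
On the other hand, \eqref{cone} gives
$$v(t',y')\le v(t,y)+K\frac{|y'-y|^2}{t'-t}\qquad\text{if } t'>t \text{ and } |y'-y|\le t'-t .$$
So, for any $(t,y),(t',y')\in Q_{1/2}$ with $|y-y'|\le\delta$,
$$v(t',y')\le v(-\tfrac34,y'')+16K\delta^2\le v(\tfrac34,y'')+18K\delta^2\le v(t,y)+22K\delta^2 .$$
Since $v(0)=0$, a chain of at most $1/\delta$ such steps gives $|v|\le22K\delta$ in $Q_{1/2}$.

Set $A(\xi)=\chi(\xi)D^2H_M((1,0)+\xi)$, where $\chi\in C_c^\infty(B_{1/2})$ is nonnegative and equals $1$ on $B_{1/4}$. Then $v$ is a viscosity solution of $\tr(A(\nabla v)D^2v)=0$. This is clear in $O$. Near a point outside $O$ we have $v_t\le-3/4+o(1)$. A test function touching $v$ there, from either side, has $t$-derivative at most $-3/4$, so $A$ vanishes at its gradient.

Choose $\delta$ with $22K\delta\le\ve_0$, and then $\eta$. By Lemma \ref{savin}, in $B_{1/4}$ the gradient $\nabla w$ is $1$-Lipschitz and stays within $1/4$ of $(1,0)$. On this range of $\xi$, the map $G(Z_M(\xi))=MP_M(\xi)Z_M(\xi)/|Z_M(\xi)|$ is $CM$-Lipschitz. This gives (ii) for small $\rho$.
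\end{proof}

\begin{theorem}\label{hom}
There is $\alpha_0=\alpha_0(d,q)\in(0,1)$ with the following property. If $f=0$ and $|\nabla u|\le K$ in $B(x_0,R)$, then
$$|G(\nabla u(x))-G(\nabla u(x_0))|\le C(d,q,K)\,(|x-x_0|/R)^{\alpha_0}\quad\text{in }B(x_0,R).$$
\end{theorem}

\begin{proof}
The hypothesis of Lemma \ref{alt} holds with $M_0=K$ and $L_0=R/C_K$. Whenever (i) holds for $(L_k,M_k)$, the hypothesis holds for $L_{k+1}=\rho L_k$ and $M_{k+1}=(1-\eta)M_k$. After a number of steps depending only on $d,q,K$ we have $M_k\le1$. From then on we use the constants $\eta,\rho$ corresponding to $K=1$, and we define $\alpha_0$ from these by $(\rho\sqrt{1-\eta})^{\alpha_0}=1-\eta$.

Set $R_k=L_k\sqrt{M_k/K}$. Then $R_{k+1}\ge cR_k$ and $M_k\le C(R_k/R)^{\alpha_0}$. The ball $B(x_0,R_k)$ lies in all the tubes of step $k$, so $s\le M_k$ there. If (i) always holds, this proves the estimate. If (ii) first occurs at step $k$, it proves the estimate for $|x-x_0|\ge\rho R_k$. For smaller distances, (ii) gives the bound $CM_k|x-x_0|/R_k\le C(|x-x_0|/R)^{\alpha_0}$.
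\end{proof}

\section{From $f=0$ to $f\in L^r$}

\begin{theorem}\label{holder}
Let $d\ge2$, $q>1$ and $f\in L^r_{loc}(\Omega)$ with $r>d$. There is $\alpha_1=\alpha_1(d,q,r)>0$ such that $G(\nabla u)\in C^{0,\alpha_1}_{loc}(\Omega)$ for every solution $u$ of \eqref{eq}. Consequently $g(\nabla u)$ is locally H\"older continuous for every locally H\"older function $g$ vanishing on $B_1$, and in particular for $g=F$.
\end{theorem}

\begin{proof}
We work in a relatively compact open set where $|\nabla u|\le K$. Given a ball $B_R=B(x_0,R)$ in this set, let $\bar u$ minimize $\int_{B_R}H(\nabla\bar u)$ with boundary values $u$. By truncation we may assume $|u-\bar u|\le2KR$. Since $\int_{B_R}H(\nabla\bar u)\le H(K)|B_R|$, Lemma \ref{known} bounds $|\nabla\bar u|$ in $B_{R/2}$ in terms of $d,q,K$. With $\gamma=1-d/r$, the two equations give
$$\int_{B_R}(F(\nabla u)-F(\nabla\bar u))\cdot\nabla(u-\bar u)=-\int_{B_R}f(u-\bar u)\le CR^{d+\gamma}.$$
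The point $z-G(z)$ is the projection of $z$ on the closed unit ball, and $F(z)$ belongs to the normal cone at this point. Hence
$$(F(z)-F(z'))\cdot(z-z')\ge(F(z)-F(z'))\cdot(G(z)-G(z'))\ge0.$$
Since $F=|G|^{q-2}G$, on bounded sets the middle term is at least $c|G(z)-G(z')|^m$, with $m=\max\{q,2\}$.

Let $\tau=\gamma/(2d)$ and $\vr=R^{1+\tau}$, with $R$ so small that $\vr\le R/2$. Applying Theorem \ref{hom} to $\bar u$, we get
$$\vr^{-d}\int_{B(x_0,\vr)}|G(\nabla u)-G(\nabla\bar u(x_0))|^m\le C\big(R^{\gamma/2}+R^{\tau m\alpha_0}\big).$$
The right hand side is at most $C\vr^{m\alpha_1}$ for some $\alpha_1(d,q,r)>0$, and Campanato's criterion applies.

For the last statement, note that $g(z)=\tilde g(G(z))$, where $\tilde g(Y)=g(Y+Y/|Y|)$ and $\tilde g(0)=0$. Suppose that $g$ is locally $\theta$-H\"older, and let $|Y|\ge|Y'|$ be bounded. Then $|\tilde g(Y)-\tilde g(Y')|$ is at most both $C|Y|^\theta$ and $C(|Y-Y'|/|Y|)^\theta$, hence at most $C|Y-Y'|^{\theta/2}$.
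\end{proof}

\section{The exponent $2/3$ in dimension 2}

From now on $d=2$. We say that two functions have a \emph{contact} at a point if their derivatives of order $0$, $1$ and $2$ agree there. The first two lemmas are versions of classical facts about nodal lines.

\begin{lemma}\label{six}
Let $w$ and $W$ be analytic solutions of $\nabla\cdot(\nabla\mathcal H(\nabla w))=0$ with a contact at $\zeta_0$, where $\mathcal H$ is analytic with positive definite Hessian near $\nabla w(\zeta_0)$. Suppose that $w-W$ does not vanish identically near $\zeta_0$. Then there are points $\zeta_1,\dots,\zeta_6$ arbitrarily close to $\zeta_0$, lying in cyclic order on six distinct half-lines from $\zeta_0$, such that $(-1)^j(w-W)>0$ on $(\zeta_0,\zeta_j]$ and $\nabla w(\zeta_j)\ne\nabla W(\zeta_j)$.
\end{lemma}

\begin{proof}
The difference solves a linear elliptic equation in divergence form with analytic coefficients. The first nonzero term of its Taylor series has degree $k\ge3$ and solves the equation with coefficients frozen at $\zeta_0$. In a suitable affine complex coordinate $\omega$ this term is $\mathrm{Re}\,\omega^k$. Take the half-lines $\arg\omega=j\pi/k$.
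\end{proof}

\begin{lemma}\label{top}
Let $\B$ be a closed Jordan domain, $\varphi\in C(\B)$ and $\eta>0$. Let $\zeta_1,\dots,\zeta_6$ lie in cyclic order on six distinct half-lines from $\zeta_0$, with the segments $[\zeta_0,\zeta_j]$ interior to $\B$. Suppose that $(-1)^j\varphi>-\eta$ on $[\zeta_0,\zeta_j]$ and $(-1)^j\varphi(\zeta_j)>\eta$. Let $D_j$ be the component of $\{\zeta\in\B:(-1)^j\varphi(\zeta)>\eta\}$ containing $\zeta_j$. If $D_1,D_3,D_5$ all meet $\partial\B$, then $D_2,D_4,D_6$ are distinct.
\end{lemma}

\begin{proof}
Suppose that $D_j=D_k$ for two even indices $j\neq k$. A path in $D_j$ from $\zeta_j$ to $\zeta_k$, together with the two segments, forms a closed curve $\Gamma\subset\B$ on which $\varphi>-\eta$. Choose odd indices $i,i'$ whose half-lines separate $\zeta_j$ from $\zeta_k$. On $[\zeta_i,\zeta_0]\cup[\zeta_0,\zeta_{i'}]$ we have $\varphi<\eta$, so $\Gamma$ meets this broken line only at $\zeta_0$, where it crosses it.

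The winding numbers of $\Gamma$ around $\zeta_i$ and $\zeta_{i'}$ therefore differ, and we may assume that the first is nonzero. Since $D_i$ is connected and disjoint from $\Gamma$, the winding number is nonzero on $D_i$. But it vanishes on $\partial\B\setminus\Gamma$, so $D_i$ does not meet $\partial\B$.
\end{proof}

We now build the comparison solution. The equation
$$(\vr-1)R''+\beta R'=4\beta R/\vr$$
has a regular singular point at $\vr=1$, with exponents $0$ and $1-\beta<1$. It therefore has a solution $R$ analytic on $[1,\infty)$ with $R(1)=1$. This solution satisfies $R'(1)=4$ and $R''(1)=12\beta/q$. Set $a=R'$, $b=R/\vr$ and $\mu=a/b$. Then
$$a'=\frac{\beta(4b-a)}{\vr-1},\qquad b'=\frac{a-b}{\vr},\qquad \mu'=\frac{\beta(4-\mu)}{\vr-1}-\frac{\mu(\mu-1)}{\vr}.$$
Let $\mu_0\in(1,4)$ solve $\beta(4-\mu_0)=\mu_0(\mu_0-1)$. We have $\mu(1)=4$ and $\mu'(1)<0$. For $\vr>1$, $\mu'<0$ where $\mu=4$ and $\mu'>0$ where $\mu=\mu_0$. Hence $\mu_0<\mu<4$ for $\vr>1$. It follows that $a,b,a',b'>0$ on $[1,\infty)$ and that $a,b\to\infty$.

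Extend $R$ by $R=\vr^4$ for $\vr\le1$. Then $a$ and $b$ are continuous and strictly increasing on $[0,\infty)$, with $b\le a\le4b$. Let $\phi(\vr e^{i\theta})=R(\vr)\cos2\theta$. In complex notation,
\begin{equation}\label{X}
X(\vr e^{i\theta}):=\nabla\phi(\vr e^{i\theta})=Ae^{-i\theta}+Be^{3i\theta},\qquad A=\frac a2+b,\quad B=\frac a2-b,\quad |B|\le\frac A3 .
\end{equation}

\begin{lemma}\label{astroid}
The map $X$ is a homeomorphism of $\R^2$. The function $U$ defined by
$$U(X(z))=z\cdot X(z)-\phi(z)=\vr(a-b)\cos2\theta,\qquad z=\vr e^{i\theta},$$
is a $C^1$ solution of \eqref{eq} in $\R^2$ with $f=0$, and $\nabla U=X^{-1}$. For $\alpha>2/3$, $G(\nabla U)$ is not of class $C^{0,\alpha}$ near $(4,0)$.
\end{lemma}

\begin{proof}
Take two distinct points $\vr_1e^{i\theta_1}$, $\vr_2e^{i\theta_2}$ and set $\delta=(\theta_1-\theta_2)/2$. Then
\begin{multline*}
|A_1e^{-i\theta_1}-A_2e^{-i\theta_2}|^2-|B_1e^{3i\theta_1}-B_2e^{3i\theta_2}|^2\\
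=2(a_1-a_2)(b_1-b_2)+4A_1A_2\sin^2\delta-4B_1B_2\sin^23\delta .
\end{multline*}
This is positive, because $|B|\le A/3$ and $|\sin3\delta|<3|\sin\delta|$ unless $\sin\delta=0$. So $X$ is injective. It is also continuous and proper, hence a homeomorphism.

For $|z|\le1$ we have $X(z)=(4z_1^3,-4z_2^3)$. Thus $X(\overline{B_1})$ is bounded by an astroid, and in it $U=3|x_1/4|^{4/3}-3|x_2/4|^{4/3}$ is Aronsson's function. For $\vr=1+s>1$, in the frame $\nu=e^{i\theta}$, $\tau=ie^{i\theta}$,
\begin{equation}\label{hess}
D^2\phi=\begin{pmatrix}a'\cos2\theta&-2b'\sin2\theta\\-2b'\sin2\theta&-\frac{s}{\beta\vr}a'\cos2\theta\end{pmatrix}.
\end{equation}
The determinant is negative. So outside the astroid $U$ is analytic, with $\nabla U=X^{-1}$ and $D^2U=(D^2\phi)^{-1}$. In particular it satisfies
\begin{equation}\label{nondiv}
\beta U_{\nu\nu}+\frac{s}{1+s}U_{\tau\tau}=0,
\end{equation}
which is \eqref{eq} with $f=0$. Since $U$ and $X^{-1}$ are continuous, $U\in C^1(\R^2)$. The field $F(\nabla U)$ is continuous and is divergence free off a piecewise smooth curve, hence everywhere.

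Finally, take $\vr=1+6\theta^2/a'(1)$. Since $X(e^{i\theta})=4-6\theta^2+O(|\theta|^3)$, formula \eqref{X} gives $X(\vr e^{i\theta})=4+O(|\theta|^3)$. At this point $|G(\nabla U)|=6\theta^2/a'(1)$, while $G(\nabla U)=0$ at $(4,0)$.
\end{proof}

\begin{theorem}\label{twothirds}
Let $d=2$, $q>1$ and $f=0$. If $|\nabla u|\le K$ in $B_2$, then $s^{3/2}\nu$, extended by zero, is Lipschitz in $B_1$, with a constant depending only on $q$ and $K$. In particular $G(\nabla u)\in C^{0,2/3}_{loc}(\Omega)$ for every solution, and for no $q$ can $2/3$ be replaced by a larger number.
\end{theorem}

\begin{proof}
Let $\zeta_0\in B_1$ be a point with $s(\zeta_0)>0$ and $D^2u(\zeta_0)\neq0$. By \eqref{nondiv}, $D^2u(\zeta_0)$ is determined by $(u_{\nu\nu},u_{\nu\tau})$. By \eqref{hess}, for $\vr=1+s(\zeta_0)$ the vector $\lambda^{-1}(U_{\nu\nu},U_{\nu\tau})$ takes every nonzero value as $\theta$ and $\lambda>0$ vary. So, after a rigid motion and the addition of a constant, $u$ has a contact at $\zeta_0$ with $\lambda U(\cdot/\lambda)$ for some $\lambda>0$. Inverting \eqref{hess}, we find at $\zeta_0$
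\begin{equation}\label{bern}
u_{\nu\nu}^2+s\,u_{\nu\tau}^2+s^2u_{\tau\tau}^2\le\frac{C}{\lambda^2}\,\frac{s}{s\cos^22\theta+\sin^22\theta}\le\frac{C}{\lambda^2},\qquad C=C(q,K).
\end{equation}

We claim that $\lambda\ge\lambda_0(q,K)>0$. Replace $u$ by $u(\lambda\,\cdot)/\lambda$. Now $u$ has a contact with $U$ at a point $\zeta_0\in X(\overline{B_K})$, and $|\nabla u|\le K$ in $B(\zeta_0,1/\lambda)$. Let $\B=X(\overline{B_\vr})$, where $\vr>K$ will depend only on $q$ and $K$. If the claim fails, we may assume that $\B\subset B(\zeta_0,1/\lambda)$. Set $\varphi=u-U$.

Parametrize $\partial\B$ by $\theta\mapsto X(\vr e^{i\theta})$. By \eqref{X} and $u(\zeta_0)=U(\zeta_0)$, the supremum norm and the Lipschitz constant of $u$, as a function of $\theta$, are at most $CKa(\vr)$. On the other hand $U=\vr(a-b)\cos2\theta$, with $\vr(a-b)\ge(1-1/\mu_0)\vr\,a(\vr)$. So we can fix $\vr$ so large that, for all small $\eta>0$, the set $\{\varphi>\eta\}\cap\partial\B$ consists of exactly two arcs.

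The function $\varphi$ does not vanish identically near $\zeta_0$. Otherwise, consider the points of the connected set $X(\{1<|z|<\vr\})$ near which $u=U$. They form a nonempty open set, which is also relatively closed, by the continuity of $G(\nabla u)$ and analyticity. This contradicts $|\nabla u|\le K<\vr$.

Take the points $\zeta_j$ of Lemma \ref{six} and, for small $\eta$, the components $D_j$ of Lemma \ref{top}. Each $D_j$ meets $\partial\B$. If not, we could test both equations with $(\varphi-(-1)^j\eta)1_{D_j}$ and get
$$\int_{D_j}(F(\nabla u)-F(\nabla U))\cdot(\nabla u-\nabla U)=0,$$
although the integrand is nonnegative, and positive near $\zeta_j$. By Lemma \ref{top}, $D_2,D_4,D_6$ are distinct. Each of them contains one of the two arcs, which is impossible. The claim is proved.

Now \eqref{bern} gives $|\nabla s|\le Cs^{-1/2}$ and $|\nabla\nu|\le C/s$ in $B_1\cap\{s>0\}$. So the continuous field $Y=s^{3/2}\nu$ has bounded gradient where it is nonzero, and is therefore Lipschitz. Finally $G(\nabla u)=|Y|^{-1/3}Y$, and optimality is contained in Lemma \ref{astroid}.
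\end{proof}

\section{The optimal exponent for $f\in L^r$ in dimension 2}

Fix $\alpha$ with $0<\alpha\le\alpha^*$ and $\alpha<2/3$. Set
$$\kappa=\frac1\alpha-\frac12>1,\qquad \kappa_r=\frac1{\alpha_r}-\frac12=\frac{\beta+1/(2r)}{1-2/r}\le\kappa .$$
A change of variables in \eqref{resc} gives, on corresponding sets,
\begin{equation}\label{fnorm}
\|\tilde f\|_{L^r}=(L/M^{\kappa_r})^{1-2/r}\,\|f\|_{L^r}.
\end{equation}

Our blow-ups will solve the limit equation $\nabla\cdot(\nabla H_0(\nabla w))=0$. Write $S=P_0(\nabla w)=w_t+w_y^2/2$ and $D=\partial_t+w_y\partial_y$. Where $S>0$, the limit equation reads
\begin{equation}\label{lim}
\partial_t(S^\beta)+\partial_y(S^\beta w_y)=0,\qquad\text{that is,}\qquad\beta\,DS+Sw_{yy}=0 .
\end{equation}
It is invariant under translations, the addition of constants, and the maps
$$w\mapsto w(t,y-at)+ay-\frac{a^2t}2,\qquad w\mapsto m\tau\,w\Big(\frac t\tau,\frac y{\tau\sqrt m}\Big)\quad(m>0,\ \tau\neq0).$$
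We call the compositions of these maps \emph{symmetries}.

Let $\lambda=\beta/q\in(0,1)$ and $V=\{t\le0,\ 3|y|\le(-2t)^{3/2}\}$. In $V$ define $W=t^2/2-|3y|^{4/3}/4$. Outside $V$ define $W$ in terms of parameters $S>0$ and $\theta\in\R$ by
\begin{equation}\label{cusp}
t=\lambda S-\frac{\theta^2}2,\qquad y=-\theta\Big(\frac{\theta^2}3+\frac Sq\Big),\qquad W=\frac\lambda2S^2-\Big(1-\frac\lambda2\Big)S\theta^2-\frac{\theta^4}8 .
\end{equation}
Note that $W(\vr^2t,\vr^3y)=\vr^4W(t,y)$. The images of $W$ under symmetries will be called \emph{cusp solutions}.

\begin{lemma}\label{cusplem}
The function $W$ is a $C^1$ weak solution of the limit equation in $\R^2$. In $V$ we have $P_0(\nabla W)\le0$. Outside $V$, $W$ is analytic, with $P_0(\nabla W)=S$ and $W_y=\theta$. If $w$ is a smooth solution of \eqref{lim} with $S>0$ and $DS\ne0$ at a point $\zeta_0$, then some cusp solution has a contact with $w$ at $\zeta_0$.
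\end{lemma}

\begin{proof}
For fixed $t$ we have $S=(t+\theta^2/2)/\lambda$, and $y$ is strictly decreasing in $\theta$. Hence \eqref{cusp} maps $\{S>0\}$ bijectively onto $\R^2\setminus V$ and $\{S=0\}$ onto $\partial V$. Differentiating, we get
$$dt=\lambda\,dS-\theta\,d\theta,\qquad dy-\theta\,dt=-\theta\,dS-\frac Sq\,d\theta,\qquad dW=\Big(S-\frac{\theta^2}2\Big)dt+\theta\,dy .$$
The Jacobian is $-J$, with $J=\theta^2+\lambda S/q>0$. The form
\begin{equation}\label{stream}
S^\beta(dy-\theta\,dt)=-\tfrac1q\,d(S^q\theta)
\end{equation}
is closed, which is \eqref{lim}. In $V$ we have $P_0(\nabla W)=t+|3y|^{2/3}/2\le0$, and the two definitions of $W$ and $\nabla W$ agree on $\partial V$. As in Lemma \ref{astroid}, $W$ is a weak solution.

By \eqref{lim}, the first and second derivatives of a solution at a point are determined by $S$, $w_y$, $DS$ and $S_y$. The ratio $\sqrt S\,S_y/DS$ is invariant under symmetries. For $W$ we have $DS=S/(qJ)$ and $S_y=-\theta/J$, so this ratio equals $-q\theta/\sqrt S$ and takes every real value. Once the ratio is matched, the parameters $m$, $\tau$ and $a$ adjust $S$, $DS$ and $w_y$, in this order.
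\end{proof}

The next lemma plays the role of the nodal count in Theorem \ref{twothirds}. It needs only a one-sided bound on the gradients.

\begin{lemma}\label{rigid}
Let $w_n$ be Lipschitz functions whose domains eventually contain every bounded set, and which solve $\nabla\cdot(F_n(\nabla w_n))=f_n$. Here $F_n$ is the gradient of a convex $C^1$ function, $F_n\to F_0:=\nabla H_0$ locally uniformly, and $f_n\to0$ in $L^1_{loc}$. Suppose there is $C_0$ such that, for every $A$ and all $n\ge n(A)$,
\begin{equation}\label{growth}
\partial_tw_n+a\,\partial_yw_n-\frac{a^2}2\le C_0\big(1+|a|+|t|^{1/2}+|y|^{1/3}\big)^{3\alpha}\quad\text{for }|a|,|t|,|y|\le A .
\end{equation}
Suppose that near $\zeta_0$ the $w_n$ converge in $C^1$ to an analytic solution $w$ of \eqref{lim} with $S>0$. If a cusp solution has a contact with $w$ at $\zeta_0$, then it coincides with $w$ near $\zeta_0$.
\end{lemma}

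\begin{proof}
The hypotheses are preserved by symmetries, with new $F_n$, $f_n$ and $C_0$. So we may assume that the cusp solution is $W$. Suppose that $w-W$ does not vanish identically near $\zeta_0$, and set $\varphi_n=w_n-W$.

\emph{Step 1: the domain.} The curves $\{S^q\theta=\mp1\}$ are graphs $y=\pm Y(t)$, $t\in\R$, with $Y>0$. By \eqref{stream} their slope is $\theta$. For $t_*>2$ let
$$\B=\{|t|\le t_*,\ |y|\le Y(t)\},\qquad E=(\B\setminus\mathrm{int}\,V)\cap\{t\le-t_*+1\}.$$
The set $E$ consists of two connected strips, and $S^q|\theta|\le1$ on $\B\setminus V$.

On $E$ we have $\theta^2\ge2(t_*-1)$ and $S\le1$. Hence $W=-\theta^4/8+O(\theta^2)$ and $y^2/(2|t|)=\theta^4/9+O(\theta^2)$ there. On the side $\B\cap\{t=t_*\}$ we have $S\ge t_*$, $|\theta|\le1/S$ and $|y|\le2$. So we can fix $t_*$, depending only on $q$, such that
\begin{equation}\label{sides}
W\le-\frac{y^2}{2|t|}-2\ \text{ on }E,\qquad W\ge\frac{y^2}{2t}+2\ \text{ on }\B\cap\{t=t_*\}.
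\end{equation}
Fix $A$ larger than $t_*$, than $4Y$ and than $|Y'|$ on $[-t_*,t_*]$.

\emph{Step 2: the boundary values.} Replace $w_n$ by $\vr^{-4}w_n(\vr^2t,\vr^3y)$, a symmetry that fixes $W$. For $|a|,|t|,|y|\le A$, the right hand side of \eqref{growth} becomes $O(\vr^{3\alpha-2})$, and $3\alpha<2$. Given $\ve>0$, we may thus assume that $|\zeta_0|+|W(\zeta_0)|<\ve$ and that, for large $n$, the left hand side of \eqref{growth} is at most $\ve$ in this range. Then
\begin{equation}\label{curve}
\frac d{dt}\,w_n(t,\gamma(t))\le\frac{\gamma'(t)^2}2+\ve
\end{equation}
along every $C^1$ graph in $(-A,A)^2$ with $|\gamma'|\le A$. If $\ve$ is small and $n$ is large, we obtain:
\begin{itemize}
\item[(a)] $\varphi_n\ge1$ on $E$, and $\varphi_n\le-1$ on the side $t=t_*$;
\item[(b)] $\varphi_n$ is decreasing in $t$ along the two sides $y=\pm Y(t)$.
\end{itemize}
For (a), use \eqref{sides} and apply \eqref{curve} on the segments joining $\zeta_0$ to these sets. For (b), note that $dW/dt=S+\theta^2/2$ along these two sides, where $S$ has a positive minimum.

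Choose the points $\zeta_j$ of Lemma \ref{six} close to $\zeta_0$, and $\eta\in(0,1)$ with $(-1)^j(w-W)(\zeta_j)>\eta$. For large $n$, Lemma \ref{top} applies to $\varphi_n$. The components $D_j$ depend on $n$, but each contains a fixed small disc $\Delta_j$ centred at $\zeta_j$.

\emph{Step 3: a maximum principle.} Fix $j$ and a Lipschitz function $\tilde W$ on $\B$ that equals $W$ on $\Delta_j$. We claim that for large $n$ there is no open set $D'$, with $\Delta_j\subset D'\subset\B$, such that
$$F_0(\nabla\tilde W)=F_0(\nabla W)\ \text{ in }D',\qquad w_n-\tilde W=(-1)^j\eta\ \text{ on }\partial D'.$$
Suppose that such sets exist along a subsequence. The functions $\psi_n=(w_n-\tilde W-(-1)^j\eta)1_{D'}$ are Lipschitz and supported in $\B$. By \eqref{growth} with $a=\pm1$, they satisfy $\partial_t\psi_n\pm\partial_y\psi_n\le C$. Since they have compact support, this gives $\|\psi_n\|_{L^\infty}+\|\nabla\psi_n\|_{L^1}\le C$. Testing the equations of $w_n$ and $W$ with $\psi_n$, we get
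$$\int_{D'}\big(F_n(\nabla w_n)-F_n(\nabla\tilde W)\big)\cdot(\nabla w_n-\nabla\tilde W)=-\int f_n\psi_n+\int(F_0-F_n)(\nabla\tilde W)\cdot\nabla\psi_n\to0 .$$
The integrand on the left is nonnegative. Its integral over $\Delta_j$ has a positive limit, because $\nabla w(\zeta_j)\ne\nabla W(\zeta_j)$ and $H_0$ is strictly convex where $P_0>0$. This proves the claim.

\emph{Step 4: the count.} By Step 3 with $\tilde W=W$, every $D_j$ meets $\partial\B$. By Lemma \ref{top}, $D_2,D_4,D_6$ are distinct. By (a), each strip of $E$ lies in a single component of $\{\varphi_n>\eta\}$. So some even $D_j$ is disjoint from $E$, and along a subsequence $j$ is fixed. In particular $D_j\cap\{t\le-t_*+1\}\subset V$.

By (a), $D_j$ does not meet the side $t=t_*$. By (b), it does not meet the sides $y=\pm Y(t)$, since it could follow them backwards to $E$. So it meets the side $t=-t_*$. This side meets $E$, so it cannot be contained in $\{\varphi_n>\eta\}$. Hence $w_n\le\max_\B W+1$ at one of its points. By \eqref{curve}, $w_n\le C_1$ on the segment $\B\cap\{t=-t_*+1/2\}$, with $C_1$ independent of $n$.

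Set $\tilde W=W+\Lambda(-t_*+1-t)_+$, with $\Lambda>0$ so large that $\tilde W>C_1$ on that segment. In $V$ we have $P_0(\nabla\tilde W)\le P_0(\nabla W)\le0$, so $F_0(\nabla\tilde W)=F_0(\nabla W)$ in $D_j$. The set
$$D'=D_j\cap\{t>-t_*+1/2\}\cap\{w_n-\tilde W>\eta\}$$
is open and contains $\Delta_j$. Since $\tilde W\ge W$, we have $w_n-\tilde W=\eta$ on $\partial D'$. This contradicts Step 3.
\end{proof}

We return to \eqref{eq}. Suppose that $\overline{B_2}\subset\Omega$ and $|\nabla u|\le K$ in $B_2$. For $x\in B_1$ with $s(x)>0$, let $\ell(x)$ be the largest $L\le1/C_K$ such that the rescaling $w$ of $u$ in $T_{\nu(x)}(x;L,s(x))$ satisfies
\begin{equation}\label{box}
|w_t-1|\le1/4,\qquad |w_y|\le1/4\qquad\text{in }Q_1 .
\end{equation}
We call $T_{\nu(x)}(x;\ell(x),s(x))$ the \emph{regular tube} of $x$. In it, $s\ge\frac34s(x)$.

\begin{lemma}\label{scale}
There is $c>0$ such that $\ell(x)\ge c\,s(x)^\kappa$ for all $x\in B_{1/2}$ with $s(x)>0$.
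\end{lemma}

\begin{proof}
\emph{Step 1: the blow-up.} We select points as in the usual doubling arguments (see \cite{PQS}). If $|G(\nabla u(x'))-G(\nabla u(x))|\le c\,s(x)^2$ with $c$ small, then $|\nabla u(x')-\nabla u(x)|\le\frac14\min\{s(x),\sqrt{s(x)}\}$. So Theorem \ref{holder} gives $\ell\ge c\,s^m$, with $m=2/\alpha_1$. Let $N=s^\kappa/\ell$, so that $N\le Cs^{-m}$.

Suppose that $(1-|x|)N(x)$ is unbounded on $B_1\cap\{s>0\}$. The functions
$$(1-|x|)\,N(x)\min\{1,n\,s(x)\}^m$$
are bounded, and their suprema tend to infinity. Let $x_n$ be a point where half of the supremum is exceeded. Write $d_n=1-|x_n|$, and let $s_n,\ell_n,N_n$ be the values of $s,\ell,N$ at $x_n$. Then $d_nN_n\to\infty$, and hence $s_n\to0$, $\ell_n\to0$ and $d_n/\ell_n\to\infty$. The choice of $x_n$ gives
\begin{equation}\label{doub}
\ell(x)\ge\frac{\ell_n}4\Big(\frac{s(x)}{s_n}\Big)^\kappa\min\Big\{1,\frac{s(x)}{s_n}\Big\}^m\qquad\text{if }|x-x_n|<\frac{d_n}2,\ s(x)>0.
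\end{equation}
Let $w_n$ be the rescaling in the regular tube of $x_n$, regarded as a function on the image of $B(x_n,d_n/2)$. These domains eventually contain every bounded set. Since $\ell_n\le s_n^{\kappa_r}/N_n$, \eqref{fnorm} shows that the right hand sides tend to $0$ in $L^r$. By Lemma \ref{ell}, a subsequence converges in $C^1_{loc}(Q_1)$ to an analytic solution $w$ of \eqref{lim}, with $S\ge3/4$, $w(0)=0$ and $\nabla w(0)=(1,0)$.

\emph{Step 2: proof of \eqref{growth}.} For $k\ge2$ in a bounded range, $n$ large and every unit vector $e'$, we claim that
$$\partial_{e'}u\le1+ks_n\quad\text{in }T_{e'}\big(x_n;k^\kappa\ell_n/(4C_K),ks_n\big).$$
If this fails at $x$, then $s(x)>ks_n$ and $\cos\angle(e',\nu(x))>1/(1+s(x))$, so that $\sin\angle(e',\nu(x))\le\sqrt{2s(x)}$. By Lemma \ref{tubes} and \eqref{doub}, $x_n$ lies in the regular tube of $x$. Thus $s_n\ge\frac34s(x)>\frac32s_n$, which is absurd.

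Take $e'=e_a$, formed with $e=\nu(x_n)$ and $M=s_n$. The point with coordinates $(t,y)$ lies in the above tube if
$$|t+s_nay|<k^\kappa/(4C_K),\qquad |y-at|<k^{1/\alpha}/(4C_K).$$
Let $\vr=1+|a|+|t|^{1/2}+|y|^{1/3}$. Since $3\alpha\kappa>2$, both conditions hold for $k=C\vr^{3\alpha}$ and $n\ge n(A)$, with $C$ independent of $A$. Now \eqref{ea} gives \eqref{growth}.

\emph{Step 3: continuation.} Let $W_*$ be analytic on a connected open set $O$, with $P_0(\nabla W_*)>0$. Suppose that $\nabla w_n\to\nabla W_*$ uniformly near some point $\zeta\in O$. We claim that the convergence is then locally uniform in $O$.

Let $\xi=\nabla W_*(\zeta)$, and let $x$, which depends on $n$, be the point with coordinates $\zeta$. Then $s(x)/s_n\to P_0(\xi)$, and $\nu(x)=e_{a_n}$ with $a_n\to\xi'$. By \eqref{doub}, the regular tube of $x$ contains, in the variables $(t,y)$, a disc $B(\zeta,\ve)\subset O$. The radius $\ve$ can be taken independent of $n$ and locally bounded below as a function of $\zeta\in O$. By \eqref{box}, in this disc $\nabla w_n$ takes values in a convex set, bounded independently of $n$, on which $P_{s_n}\ge P_0(\xi)/2$. By Lemma \ref{ell}, $\nabla w_n$ is precompact for local uniform convergence in the disc, and its limits are analytic. They equal $\nabla W_*$ near $\zeta$, hence in the whole disc. The claim follows because $O$ is connected.

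\emph{Step 4: the limit.} Suppose first that $DS\ne0$ at some point of $Q_1$. By Lemmas \ref{cusplem} and \ref{rigid}, $w$ coincides near this point with a cusp solution $W_*$. By Step 3, $W_*$ satisfies the inequality in \eqref{growth}, for all $a$, throughout the connected set $\{P_0(\nabla W_*)>0\}$. By symmetry $W$ does so outside $V$, with another constant. But $W_t(t,0)=t/\lambda$ for $t>0$, and $3\alpha/2<1$, which is a contradiction.

Hence $DS\equiv0$, and $w_{yy}\equiv0$ by \eqref{lim}. Writing $w=g(t)y+h(t)$, we get $g''=0$ and $h''=-2gg'$. Therefore $w=t+\gamma ty-\gamma^2t^3/3$ for some $\gamma\in\R$. Apply Step 3 on the convex set where $P_0(\nabla w)=1+\gamma y-\gamma^2t^2/2>0$. If $\gamma\neq0$, then $w_t(0,y)=1+\gamma y$ violates \eqref{growth}. If $\gamma=0$, then $\nabla w_n\to(1,0)$ uniformly in $Q_2$, which contradicts the maximality of $\ell_n$.
\end{proof}

\begin{theorem}\label{optimal}
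Let $d=2$, $q>1$, $2<r\le\infty$, and let $\alpha^*$ be given by \eqref{astar}. If $f\in L^r_{loc}(\Omega)$, every solution of \eqref{eq} satisfies
$$G(\nabla u)\in C^{0,\alpha}_{loc}(\Omega),\qquad F(\nabla u)\in C^{0,(q-1)\alpha}_{loc}(\Omega)$$
for all $\alpha\in(0,\alpha^*]$ with $\alpha<2/3$. For each $\alpha>\alpha^*$ there is a solution with $f\in L^r$ and $G(\nabla u)\notin C^{0,\alpha}_{loc}$. For each $\alpha>\alpha_r$ there is one for which also $F(\nabla u)\notin C^{0,(q-1)\alpha}_{loc}$.
\end{theorem}

\begin{proof}
By translation and dilation it is enough to work in $B_{1/2}$, in the setting of Lemma \ref{scale}. Let $x,x'\in B_{1/2}$ with $M=s(x)\ge s(x')$ and $M>0$. Set $L=cM^\kappa\le\ell(x)$, so that $L\sqrt M=cM^{1/\alpha}$. If $|x-x'|\ge\frac12L\sqrt{M/K}$, the two H\"older bounds follow from $|G(\nabla u)|\le M$ and $|F(\nabla u)|\le M^\beta$ at both points.

Otherwise $x'\in T_{\nu(x)}(x;L/2,M)$. By \eqref{fnorm}, the rescaling in $T_{\nu(x)}(x;L,M)$ has a right hand side bounded in $L^r$. Lemma \ref{ell} then gives
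$$\frac{|G(\nabla u(x))-G(\nabla u(x'))|}{M}+\frac{|F(\nabla u(x))-F(\nabla u(x'))|}{M^\beta}\le C\Big(\frac{|x-x'|}{M^{1/\alpha}}\Big)^\gamma$$
for every $\gamma\in(0,1)$ with $\gamma\le1-2/r$. Both $\gamma=\alpha$ and $\gamma=\beta\alpha$ are admissible, since $\beta\alpha_r<1-2/r$. This proves the regularity.

We turn to the examples. For $\alpha>2/3$, use Lemma \ref{astroid}. For $\alpha>1-2/r$, take $u=2x_1+|x|^{1+\gamma}$ near the origin, with $1-2/r<\gamma<\alpha$.

For $\alpha>\alpha_r$, choose $\kappa'\in[\beta,\kappa_r]$ with $\kappa'+1/2>1/\alpha$, and with $\kappa'<\kappa_r$ if $r<\infty$. Start from $u_0=x_1+\int_0^{x_1}|\tau|^{1/\beta}d\tau$, for which $F(\nabla u_0)=(|x_1|,0)$. For $k\ge1$ let
$$x^k=(4^{-k},0),\qquad M_k=4^{-k/\beta},\qquad L_k=M_k^{\kappa'}/2\le4^{-k}/2 .$$
The tubes $T_{(1,0)}(x^k;L_k,M_k)$ are disjoint. In each of them, the rescaling of $u_0$ is bounded in $C^2$ and its $t$-derivative is at least $2^{-1/\beta}$. Fix $\chi\in C_c^\infty(Q_1)$ with $\chi_t(0)=1$ and a small $\ve>0$, and define $u$ by adding $\ve\chi$ to each of these rescalings.

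By Lemma \ref{ell}, the rescaled right hand sides are uniformly bounded. By \eqref{fnorm}, the $L^r$ norm of $f=\nabla\cdot(F(\nabla u))$ in the $k$-th tube is at most $CM_k^{(\kappa_r-\kappa')(1-2/r)}$. Outside the tubes $|f|=1$, and the origin is removable because $F(\nabla u)$ is bounded near it. So $f\in L^r_{loc}$. However, $s(x^k)\ge(1+\ve)M_k$, while $s=M_k$ at the point $x^k+(0,L_k\sqrt{M_k})$. The distance between these two points is $M_k^{\kappa'+1/2}/2=o(M_k^{1/\alpha})$. Hence $s\notin C^{0,\alpha}$ and $s^\beta\notin C^{0,\beta\alpha}$ near the origin.
\end{proof}

\section{Applications}

Let $1/p+1/q=1$. The Legendre transform of $H$ is $|\sigma|+|\sigma|^p/p$, and our results translate into regularity for the optimal flow in congested transport.

\begin{theorem}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, $1<p<\infty$, and let $f\in L^r(\Omega)$, $r>d$, have zero mean. The field $\bar\sigma$ which minimizes $\int_\Omega(|\sigma|+|\sigma|^p/p)$ under the constraints $\nabla\cdot\sigma=f$ and $\sigma\cdot n=0$ is locally H\"older continuous in $\Omega$. If $d=2$, $p\le2$ and $r<\infty$, then
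$$\bar\sigma\in C^{0,\gamma}_{loc}(\Omega),\qquad\gamma=\frac{2(q-1)(r-2)}{(2q-1)r-1}.$$
\end{theorem}

\begin{proof}
By convex duality (see \cite{BCS}), $\bar\sigma=F(\nabla u)$ for a solution $u$ of \eqref{eq}. Apply Theorems \ref{holder} and \ref{optimal}, noting that $\alpha^*=\alpha_r<2/3$ when $q\ge2$ and $r<\infty$.
\end{proof}

The corresponding statement in \cite{SV} gives continuity, in the plane and for Sobolev data $f$. The traffic intensity $|\bar\sigma|$, and with it the congested metric $1+|\bar\sigma|^{p-1}$, is now H\"older continuous in every dimension.

A second application concerns local minimizers $v$ of $\int(|\nabla v|+|\nabla v|^p/p)$ in the plane, for which $C^1$ regularity is known \cite{Tsu}. On any disc, the rotated gradient of $v$ minimizes the same energy among divergence free fields with its normal trace. By duality it equals $F(\nabla u)$ for a solution $u$ of \eqref{eq} with $f=0$. Since $F(\nabla u)=|Y|^{2\beta/3-1}Y$ with $Y=s^{3/2}\nu$, Theorem \ref{twothirds} shows that $\nabla v$ is locally H\"older continuous with exponent $\min\{1,2(q-1)/3\}$. For $p=2$, the case of unforced antiplane Bingham flow, this gives $v\in C^{1,2/3}_{loc}$, and the stream function of $F(\nabla U)$ shows that this exponent is optimal.

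\end{document}
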